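\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\wt}{\widetilde}
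\newcommand{\bs}{\backslash}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Comparison of Liu's relative trace formulae]{Comparison of Liu's relative trace formulae in arbitrary corank over real and $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare locally, in every corank $n-m$, Liu's relative trace formulae for Bessel and Fourier--Jacobi periods on $\U(n)\times\U(m)$. Over $\R$ as well as over $p$-adic fields, every Schwartz test function has a transfer, and matching is equivalent to an identity of tempered spherical characters. This extends the corank zero theorems of Boisseau, Lu and Xue, in which real transfer was obtained only on a dense subspace.
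\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the local comparison of the relative trace formulae which Liu~\cite{Liu} attached to the Gan--Gross--Prasad (GGP) periods on $\U(n)\times\U(m)$. Throughout, $E/F$ is a quadratic extension of local fields of characteristic zero, $k=n-m\ge0$ is the corank, and $r=\lfloor k/2\rfloor$. The periods are of Bessel type if $k$ is odd and of Fourier--Jacobi type if $k$ is even.

\subsection{What was known?}

An $m$-dimensional hermitian space $W$ determines an $n$-dimensional one $V\supset W$, and a space of Schwartz test functions $f^W$ on $\U(V)\times\U(W)$. For even $k$ they take values in a Weil representation. There is a similar space of test functions $f'$ on $\GL_n(E)\times\GL_m(E)$. One says that $f'$ and the collection $(f^W)_W$ match if their regular semisimple orbital integrals agree up to a transfer factor. A tempered representation $\pi$ of $\U(V)\times\U(W)$ has a spherical character $J_\pi$, and its base change has a spherical character $I_{\BC(\pi)}$. Two questions arise. Does every test function have a transfer? Do $J_\pi$ and $I_{\BC(\pi)}$ agree on matching functions?

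For $k=1$, the Jacquet--Rallis case, W.~Zhang~\cite{Zha14} proved that $p$-adic transfer exists, and Xue~\cite{Xue19} proved that over $\R$ the transferable functions are dense. The character identity is due to Beuzart-Plessis~\cite{BP21a,BP21b}, and its converse is in~\cite{BPLZZ}. For $k=0$, Boisseau, Lu and Xue~\cite[Theorems~4.3, 7.10, 7.11]{BLX2} obtained the corresponding statements, again with only density over $\R$. Exact real transfer is stated as a conjecture in the recent paper~\cite{MSY}, which studies the case of $\GL(2)$.

For $k\ge2$ the existence of transfer is Liu's smooth matching conjecture; it is recorded as an open problem in~\cite[\S6.4]{Zha21}. The proofs of the global conjectures in higher corank~\cite{BPC,BLX3} avoid this comparison by passing to Eisenstein series in corank at most one.

\subsection{What do we prove?}

We answer both questions for all $n$ and $m$. Call $\pi$ \emph{distinguished} if it has a nonzero Bessel or Fourier--Jacobi functional.

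\begin{theorem}\label{thm:main}
Let $n\ge m\ge0$, and let $F$ be real or $p$-adic.
\begin{enumerate}
\item Every $f'$ matches some collection $(f^W)_W$, and every collection matches some $f'$.
\item There is a constant $\kappa\ne0$, independent of $W$, $\pi$ and the test functions, such that
\[
J_\pi(f^W)=\kappa\,\eta(\operatorname{disc}W)^{m+r}\,I_{\BC(\pi)}(f')
\]
for all matching test functions and all distinguished irreducible tempered $\pi$.
\item Conversely, these identities imply that $f'$ and $(f^W)_W$ match.
\end{enumerate}
\end{theorem}

Here $\eta$ is the quadratic character of $E/F$. The three parts are Theorems~\ref{thm:transfer}, \ref{thm:identity} and~\ref{thm:converse}. Over $\R$ we work with Schwartz functions, as in~\cite{BLX2}, and make no claim about compact supports. The constant $\kappa$ depends on the normalizations. It has a closed form for $k\le1$~\cite{BP21b,BLX2}, but we do not compute it here.

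The proof has three steps.
\begin{itemize}
\item We prove exact real transfer for $k=0$. Descent compares the two topologies on transferable orbital integrals, up to multiplication by an invariant polynomial of high degree. We remove this loss with an identity of differential operators, which comes from a theorem of Losev~\cite{Los}.
\item We construct a surjection $\cR$ from test functions of corank zero for $V$ to test functions of corank $k$, and show that it preserves matching. This gives~(1).
\item We show that matching commutes with the spectral multipliers of both groups. For $\U(V)$ this comes from $\cR$, and for $\U(W)$ from the open Bruhat cell. A local trace formula then shows that transfer is multiplication by a function of $\pi$, and a unipotent orbital integral shows that this function is constant.
\end{itemize}
The case $k=1$ of (2) and (3) is an input, and no further global argument is needed. Like~\cite{BLX2}, we use the local Langlands correspondence for unitary groups~\cite{Mok,KMSW}.

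Several methods are borrowed. Combining descent, Fourier transforms and an uncertainty principle goes back to Jacquet~\cite{Jac}, Aizenbud--Gourevitch~\cite{AG13}, Zhang and Xue. Determining the constant by local trace formulae and unipotent orbital integrals is the method of~\cite{BP21b}, also followed in~\cite{BLX2}. The exchange of roots in Section~\ref{sec:characters} is that of~\cite{JPSS}.

\subsection{General notation and conventions}

\begin{itemize}
\item A bar denotes the conjugation of $E/F$. Fix $\tau\in E^\times$ with $\bar\tau=-\tau$, a nontrivial character $\psi$ of $F$, and a character $\mu$ of $E^\times$ extending $\eta$. Put $\psi^E(x)=\psi(\mathrm{Tr}_{E/F}\,\tau x)$ and $\varepsilon(V)=\eta(\operatorname{disc}V)$. Put $\mu_n=\mu$ for $n$ even and $\mu_n=1$ for $n$ odd.
\item Varieties are identified with their $F$-points, and $\cS$ is the Schwartz space~\cite{AG08}. On a group, $\|\cdot\|\ge2$ is an algebraic norm and $\varsigma=\log\|\cdot\|$. We write $\Xi$ for Harish-Chandra's function and $\cC^w$ for the weak Harish-Chandra Schwartz spaces of~\cite[\S2.4]{BP21b}.
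\item Representations are smooth, and are Fr\'echet of moderate growth if $F=\R$. Coinvariants are Hausdorff coinvariants. If $L\subset G$ are unimodular, then $\phi\mapsto\int_{L\bs G}(g\phi)|_{Y}\rd g$ identifies $\cS(G\times^LY)_G$ with $\cS(Y)_L$. We call this, and its analogue for Schwartz induction~\cite{CS}, \emph{Frobenius descent}.
\item Measures come from $\psi$ and from algebraic volume forms which, over $\overline F$ and up to sign, do not depend on the hermitian space. On $\U(V)$ we use the trace form, as in~\cite[\S5.2]{BLX2}. Jacobians are then independent of the hermitian space. The symbol $\doteq$ means equality up to a nonzero constant independent of the functions, the representations and the hermitian spaces.
\end{itemize}

\part{Matching test functions}

\section{Recollections}

\subsection{The two sides}
We use the same letters for unitary and general linear groups.
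\begin{itemize}
\item \emph{Unitary side.} Here $\cV=V$ is an $n$-dimensional hermitian space, with form linear in the first variable. Put $G=X=\U(V)$, $\wt G=G\times G$, $\fx=\mathfrak u(V)$ and $\bV=\{(v,\langle\cdot,v\rangle):v\in V\}$.
\item \emph{Linear side.} Here $V=F^n$ and $\cV=E^n$. Put $G=\GL_n(F)$, $X=\{s\in\GL_n(E):s\bar s=1\}$, $\fx=\tau\mathfrak{gl}_n(F)$ and $\bV=V\times V^*$. Put $\wt G=\GL_n(E)$, viewed as the group of pairs $(g,\bar g)$.
\end{itemize}
In both cases $X\subset\GL(\cV)$ and $\bV\subset\cV\times\cV^*$. The group $\wt G$ acts transitively on $X$ by $(g_1,g_2)\cdot s=g_1sg_2^{-1}$, and $G$ is the stabilizer of $1$. For a subgroup $L\subset G$ we let $\wt L$ be $L\times L$ or $L(E)$. For nilpotent $Y\in\fx$ put
\[
u(Y)=(\exp(Y/2),\exp(-Y/2))\in\wt G .
\]
Characters of $F^\times$ and $E^\times$ are viewed as characters of $G$ and $\wt G$ through the determinant on the linear side, and as trivial on the unitary side. A subscript, as in $X_V$, records the space. When both sides occur, a prime marks the linear one.

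\subsection{Orbital integrals in corank zero}
Let $G$ act on $\cS(X\times\bV)$ and $\cS(\fx\times\bV)$ by $(g\phi)(y)=\eta(g)\phi(g^{-1}y)$. Write $\bv=(v,w)$. A point $y=(s,\bv)$ is regular semisimple if $v$ and $w$ are cyclic for $s$, and then we put $O(y,\phi)=\int_G(g\phi)(y)\rd g$. Two such points on opposite sides match if an $E$-linear isomorphism carries one to the other. Equivalently, they have the same characteristic polynomial and the same numbers $ws^iv$.

On the linear side put $\Delta(s,w)=\det(w,ws,\dots,ws^{n-1})$ and
\[
\Omega(s,\bv)=\mu\bigl((\det s)^{-\lfloor n/2\rfloor}\Delta(s,w)\bigr)\quad(s\in X),\qquad
\Omega(Y,\bv)=\mu(\Delta(Y,w))\quad(Y\in\fx).
\]
On the unitary side put $\Omega=1$. We write $\phi'\leftrightarrow(\phi^V)$ if $\Omega(y')O(y',\phi')=O(y,\phi^V)$ for all $V$ and all matching $y,y'$. Under the Cayley transforms $\zeta\fc$, where $\fc(Y)=(1+Y/2)(1-Y/2)^{-1}$ and $\zeta\bar\zeta=1$, the two transfer factors differ by a smooth function of the characteristic polynomial.

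Put $(\bv,\bv')=wv'+w'v$ and define two partial Fourier transforms by
\[
\cF\phi(s,\bv')=\int_{\bV}\phi(s,\bv)\psi(-\tau^2(\bv,\bv'))\rd\bv,\qquad
\widehat\phi(Y',\bv)=\int_\fx\phi(Y,\bv)\psi(-\tr YY')\rd Y .
\]

\begin{theorem}[Zhang, Xue]\label{thm:known}
\leavevmode
\begin{enumerate}
\item If $F$ is $p$-adic, every $\phi'$ and every collection $(\phi^V)$ is transferable. If $F=\R$, the transferable ones are dense on both sides.
\item There are constants $c_1,c_2\neq0$ such that $\phi'\leftrightarrow(\phi^V)$ implies $\cF\phi'\leftrightarrow(c_1\varepsilon(V)\cF\phi^V)$ and, on $\fx\times\bV$, also $\widehat{\phi'}\leftrightarrow(c_2\varepsilon(V)^{n-1}\widehat{\phi^V})$.
\end{enumerate}
\end{theorem}

For $\fx\times\bV$ see~\cite{Zha14,Xue19}, and~\cite{Cha} for the constants. For $X\times\bV$, part~(1) is~\cite[Theorem~4.3]{BLX2}. Part~(2) for $X\times\bV$ follows by a Cayley transform, after multiplying by a cutoff function of the characteristic polynomial.

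\section{Archimedean transfer in corank zero}

In this section $F=\R$.

\begin{theorem}\label{thm:real}
On $\fx\times\bV$ and on $X\times\bV$, every $\phi'$ and every collection $(\phi^V)$ is transferable.
\end{theorem}

Put $\fy=\fx\times\bV$, and write $A=Y/\tau$ for $Y\in\fx$. We treat $\fy$ by induction on $n$, the case $n=0$ being trivial. The functions $\Omega\,O(\cdot,\phi)$ form on each side a Fr\'echet space for the quotient topology. If the two spaces coincide, so do their topologies, by the closed graph theorem.

An element of a completed tensor product of Fr\'echet spaces is a sum $\sum\lambda_ix_i\otimes y_i$ with $(\lambda_i)$ summable and $x_i,y_i\to0$, and null sequences lift along continuous surjections. Hence the existence of transfer passes to products, where we allow factors that are the same on both sides. In particular it suffices to treat the subspace of $\fy$ where $\tr A=0$. Theorem~\ref{thm:known} holds for it by extension and restriction.

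Let $\cB=\R^{2n-1}$ be the quotient of this subspace, with coordinates $\tr A^l$ ($2\le l\le n$) and $wA^lv$ ($0\le l<n$). Let $\cO_1,\cO_2$ be the two spaces of orbital integrals, \emph{in either order}.

\subsection{Descent}

\begin{lemma}\label{lem:descent}
We have $\alpha\cO_1\subset\cO_2$ for all $\alpha\in C_c^\infty(\cB\setminus\{0\})$.
\end{lemma}

\begin{proof}
We may work on $\fy$, above a small semialgebraic neighbourhood of a nonzero point of $\cB$. Let $P$ be the characteristic polynomial of $A$ at that point.

Suppose that $P=P_1P_2$ with coprime nonconstant real factors. The factorization persists nearby and splits $V$ as $V_1\oplus V_2$. So $\fy$ is locally a disjoint union of spaces induced from $\fy_{V_1}\times\fy_{V_2}$, and all pairs $(V_1,V_2)$ of the given dimensions occur as $V$ varies. Up to a constant, $\Delta$ is $\Delta_1\Delta_2$ times the resultant of the two factors, whose sign is locally constant. Frobenius descent and the induction hypothesis give the claim.

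Suppose that $P=P_1\overline{P_1}$ with $P_1,\overline{P_1}$ coprime. Then both sides are locally induced from the action of $\GL_{n/2}(\C)$ on $\mathfrak{gl}_{n/2}(\C)\times\C^{n/2}\times(\C^{n/2})^*$. Now $\Delta$ is $|\Delta_1|^2$ times the resultant, up to a constant, so the transfer factor is locally constant there. The claim follows again.

Otherwise $A$ is nilpotent and some $wA^lv$ is nonzero. Choose a real polynomial $q$ with $q(0)=1$ and $wq(A)^2v\ne0$. The substitution $(v,w)\mapsto(q(A)v,wq(A))$ is locally invertible and preserves matching, so we may assume $wv\ne0$. Write $A$ in blocks for $\cV=\ker w\oplus\C v$. This exhibits $\fy$ locally as induced from $\fy_{V_1}\times\R^2$, where $\dim V_1=n-1$, and $\Omega$ restricts to a constant multiple of the transfer factor of $V_1$. We conclude by induction.
\end{proof}

\begin{lemma}\label{lem:loss}
Let $p$ be a continuous seminorm on $\cO_2$. For every homogeneous invariant polynomial $P$ of sufficiently large degree $d$, there is a continuous seminorm $q$ on $\cO_1$ such that $p(Ph)\le q(h)$ for all $h\in\cO_1\cap\cO_2$.
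\end{lemma}

\begin{proof}
Choose $\alpha\in C_c^\infty(\cB\setminus\{0\})$ such that the functions $\alpha_j(y)=\alpha(2^jy)$, $j\in\mathbb Z$, satisfy $\sum\alpha_j^2=1$ on $\cB\setminus\{0\}$. By Lemma~\ref{lem:descent} and the closed graph theorem, $\alpha:\cO_1\to\cO_2$ is continuous. Positive dilations preserve matching, so there are $C$ and a continuous seminorm $q_1$ on $\cO_1$ with $p(\alpha_jh)\le2^{C|j|}q_1(h)$ for all $j$.

We have $\alpha_jP=2^{-jd}(\alpha P)(2^j\,\cdot)$, and $\alpha P\in C_c^\infty(\cB)$. For $j<0$ this function is supported in $\|y\|\gg2^{|j|}$. Hence
\[
q_1(\alpha_jPh)\le2^{(C'-d)|j|}q_2(h),
\]
where $C'$ does not depend on $P$, while the seminorm $q_2$ may. For $d>C+C'$ we obtain $\sum_jp(\alpha_j^2Ph)\ll q_2(h)$.

Finally let $\phi$ be a Schwartz function representing $h$ in $\cO_2$. The same scaling shows that $(1-\sum_{|j|\le J}\alpha_j^2)P\phi$ tends to $0$ in any prescribed Schwartz seminorm, once $d$ is large. So $\sum_j\alpha_j^2Ph$ converges to $Ph$ with respect to $p$.
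\end{proof}

\subsection{An identity of differential operators}
Let $\Gamma$ be the group generated by the two partial Fourier transforms and the multiplications by $\psi(t\,wv)$ and $\psi(t\tr A^2)$, $t\in\R$. We include the constants of Theorem~\ref{thm:known}(2) on the unitary side. Then $\Gamma$ acts continuously on $\cO_1$ and $\cO_2$, and the two actions agree on the intersection.

\begin{lemma}\label{lem:identity}
There are finitely many operators $x_i=g_iP_ig_i^{-1}$, with $g_i\in\Gamma$ and $P_i$ a nonconstant homogeneous invariant polynomial, with the following property. For every $d$ there are noncommutative polynomials $D_i$ in the $x_j$ such that $\sum_ix_i^dD_i=1$ on $\cO_1\cap\cO_2$.
\end{lemma}

\begin{proof}
We work on the linear side. Let $\mathsf D$ be the algebra of polynomial differential operators on $\mathfrak{sl}_n\times\C^n\times(\C^n)^*$, with the Bernstein filtration, and put $\cD=\mathsf D^{\GL_n}/(\mathsf D\mathfrak{gl}_n)^{\GL_n}$. Since $(\mathsf D\mathfrak{gl}_n)^{\GL_n}=(\mathfrak{gl}_n\mathsf D)^{\GL_n}$, an identity in $\cD$ holds on orbital integrals.

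The algebra $\operatorname{gr}\cD$ is a quotient of the ring of invariant functions on the scheme
\[
\{(A,B,I,J)\in\mathfrak{sl}_n\times\mathfrak{sl}_n\times M_{n,2}\times M_{2,n}:[A,B]+IJ=0\}.
\]
On symbols $\Gamma$ acts through $\SL_2(\R)^2$. One factor acts on the pair $(A,B)$, and the other on the space $\C^2$ which indexes the columns of $I$ and the rows of $J$. The function $wA^lv$ is an off-diagonal entry of $JA^lI$.

The invariants are generated by the traces of the words $M$ in $A,B$ and by the entries of $JMI$. Exchanging two adjacent letters of $M$ changes $JMI$ by a product of two matrices of the same kind, and changes $\tr M$ by the trace of such a matrix. So symmetrized words suffice, and these are spanned by the $\SL_2(\R)$-translates of the powers $A^l$. Moreover $\tr JA^lI=-\tr A^l[A,B]=0$. Thus the $\Gamma$-translates of $\tr A^l$ and $wA^lv$ generate $\operatorname{gr}\cD$. Choose finitely many that generate, and let $x_i$ be the corresponding operators. They generate $\cD$, and the right module $\cD/\sum x_i^d\cD$ has finite dimension.

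It remains to see that $\cD$ has no nonzero finite-dimensional module. A Fourier transform in $v$ identifies $\cD$ with the quantized Gieseker algebra $\bar{\mathcal A}_\lambda(n,2)$, the quantum Hamiltonian reduction for $\mathfrak{sl}_n\times M_{2,n}$ at the character $\lambda\tr$, with $\lambda$ an integer. By~\cite[Theorem~1.2]{Los}, that algebra can have a nonzero finite-dimensional module only if $\lambda$ is rational with denominator exactly $n$. This settles $n\ge2$. For $n=1$, the $\mathfrak{sl}_2$-triple $\mathsf e=vw$, $\mathsf f=-\partial_v\partial_w$, $\mathsf h=v\partial_v+w\partial_w+1$ satisfies $(\mathsf h-1)^2+4\mathsf{ef}=0$ in $\cD$. But this element acts by $l^2$ on the irreducible representation of dimension $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $p$ be a continuous seminorm on $\cO_2$. Apply Lemma~\ref{lem:loss} to the finitely many seminorms $p\circ g_i$. For $d$ large and $h\in\cO_1\cap\cO_2$ we get
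\[
p(h)\le\sum_ip\bigl(g_iP_i^d\,g_i^{-1}D_ih\bigr)\le\sum_iq_i(g_i^{-1}D_ih),
\]
and the right side is a continuous seminorm on $\cO_1$. So the two topologies agree on $\cO_1\cap\cO_2$. This subspace is dense in both, and evaluation at a point is continuous on both. By completeness $\cO_1=\cO_2$.

Now consider $X\times\bV$. Its Schwartz space is the sum of those of finitely many Cayley charts~\cite{AG08}. Each chart is $\fy^\circ=\{D\ne0\}$, where $D=\det(1-Y^2/4)$, and the ratio of the transfer factors is an invertible multiplier of $\cS(\fy^\circ)$. Restriction to the graph of $D$ maps $\cS(\R^\times\times\fy)$ onto $\cS(\fy^\circ)$ and preserves matching. Since transfer exists on $\R^\times\times\fy$, it exists on $\fy^\circ$.
\end{proof}

\section{Matching of test functions in arbitrary corank}

\subsection{Test functions}
Let $F$ be arbitrary again, and let $k\ge1$. Write $V=Z\oplus W$, where $Z$ has basis $z_1,\dots,z_k$. On the unitary side the sum is orthogonal and $\langle z_i,z_j\rangle=\delta_{i+j,k+1}$. Let $z_i^*$ be the dual basis, extended by zero on $W$. On both sides
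\[
\bz_i=(z_i,z_{k+1-i}^*)\in\bV,\qquad e=\tau\sum_{i<k}z_{i+1}\otimes z_i^*\in\fx .
\]
Give $z_i$ the weight $k+1-2i$ and give $W$ the weight $0$. Let $N\supset N'$ be the subgroups of $G$ whose Lie algebras are the parts of weight $\ge1$ and $\ge2$. Put
\[
H=G_WN,\qquad R=\wt N'H,\qquad \xi(u_1,u_2)=\psi(\tr e(u_1-u_2))\quad\text{for }(u_1,u_2)\in\wt N'.
\]
The character $\xi$ extends to $R$, trivially on $H$. We embed $\wt H$ in $\cG=\wt G_V\times\wt G_W$ by inclusion and projection. We now define a representation $\nu$ of $\wt H$ and a linear form $\ell_0$ on it. On the unitary side $\nu=\omega\widehat\boxtimes\bar\omega$ for a representation $\omega$ of $H$.

If $k$ is odd, then $N=N'$. We let $\nu$ be the character $\xi$, extended trivially to $\wt G_W$, and $\ell_0$ the identity.

Let $k$ be even. Then $\wt N'$ acts on $\nu$ by $\xi$. On the unitary side $\omega$ is the Heisenberg--Weil representation with splitting character $\mu^{-1}$, and $\ell_0$ is the inner product. On the linear side $\nu=\cS(\cW^*)$ and $\ell_0$ is integration over $W^*$. The elements $1+z_r\otimes x'$, $1+y\otimes z_{r+1}^*$ and $h\in\GL(\cW)$ send $\Phi(x)$ respectively to
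\[
\Phi(x+x'),\qquad\psi^E(xy)\Phi(x),\qquad\mu(\det h)^{-1}|\det h|_E^{1/2}\Phi(xh).
\]
For $\bv\in\bW$ put $Y_\bv=\tau(z_r\otimes w+v\otimes z_{r+1}^*)$ and $\ell_\bv=\ell_0\circ\nu(u(Y_\bv))$. Explicitly,
\begin{equation}\label{eq:ell}
\ell_\bv(\Phi_1\otimes\overline{\Phi_2})=\langle\omega(\exp Y_\bv)\Phi_1,\Phi_2\rangle,\qquad
\ell_\bv(\Phi)=\int_{W^*}\Phi(x+\tau w/2)\psi(\tau^2xv)\rd x .
\end{equation}
These are partial Fourier transforms, and they identify $\nu$ with $\cS(\bW)$. For $k=0$ we put $H=G$, and take $\nu$ and $\ell_\bv$ from the case $k=2$ by restriction.

A \emph{test function} is an element of $\cS(X_V\times X_W)\widehat\otimes\nu$. The group $\cG$ acts on the first factor by translations twisted by $\mu_n\boxtimes\mu_m$, and $\wt H$ acts diagonally. On the linear side, a function $f\in\cS(\cG)\widehat\otimes\nu$ is identified with the integral of $(\mu_n\boxtimes\mu_m)f$ along the fibres of $\cG\to X_V\times X_W$.

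For $k\geq1$, let $R$ act on $\cS(X_V)$ by $(\rho\varphi)(s)=\xi(\rho)\eta(\rho)\varphi(\rho^{-1}\cdot s)$, and put $\cM=\cS(X_V)_R$. By~\eqref{eq:ell} and Frobenius descent, the map
\[
f\mapsto f^\flat=\int_{R\bs\wt H}\ell_0\bigl((hf)(\cdot,1)\bigr)\rd h
\]
identifies the $\wt H$-coinvariants of the test functions with $\cM$. For $k=0$ we integrate $\ell_\bv((hf)(s,1))$ over $G\bs\wt G$ instead, and obtain $\cM=\cS(X\times\bV)_G$. We view all $\wt H$-invariant distributions as linear forms on $\cM$.

\subsection{Regular semisimple orbital integrals}
Let $V_0=W$ if $k$ is even, and let $V_0$ be spanned by $W$ and $z_{r+1}$ if $k$ is odd. For $a\in(E^\times)^r$ define $\sigma_a$ by $z_i\mapsto a_iz_{k+1-i}$ and $z_{k+1-i}\mapsto\bar a_i^{-1}z_i$ for $i\le r$. The map $(u,a,s_0)\mapsto u\cdot(\sigma_a\oplus s_0)$ identifies $\wt N\times(E^\times)^r\times X_{V_0}$ with the open Bruhat cell of $X_V$. For fixed $a$ the image is closed in $X_V$, being a fibre of the $r$ corner minors.

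A \emph{regular semisimple datum} is a triple $\gamma=(a,s_0,\bv)$ such that $(s_0,\bv)\in X_{V_0}\times\bV_0$ is regular semisimple, and $\bv=\bz_{r+1}$ if $k$ is odd. Put $s_\gamma=\sigma_a\oplus s_0$ for $k$ odd and $s_\gamma=u(Y_\bv)\cdot(\sigma_a\oplus s_0)$ for $k$ even. Define
\[
O(\gamma,f)=\int_R(\rho f^\flat)(s_\gamma)\rd\rho,\qquad
\Omega(\gamma)=\mu_n(a_1\cdots a_r)^{-1}\Omega(s_0,\bv),
\]
the latter on the linear side. For $k=0$ put $O(\gamma,f)=O((s_0,\bv),f^\flat)$. Two data match if they have the same $a$ and their components $(s_0,\bv)$ match. We write $f'\leftrightarrow(f^W)$ if $\Omega(\gamma')O(\gamma',f')=O(\gamma,f^W)$ for all $W$ and all matching data. Up to normalization these are the orbital integrals of~\cite{Liu}, and for $k=0$ those of~\cite{BLX2}. We have scaled $\bv$ so that the two sides would coincide for $E=F\times F$, cf.~\cite[\S8.2]{BLX2}.

The function $f_a(s_0,s)=\int_{\wt N}(uf)(\sigma_a\oplus s_0,s)\rd u$ is a test function for the pair $W\subset V_0$, which has corank $0$ or $1$. Unfolding the definitions gives
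\begin{equation}\label{eq:cell}
O((a,s_0,\bv),f)=O((s_0,\bv),f_a).
\end{equation}
In particular $O(\gamma,f)$ converges, and is continuous in $\gamma$ and in $f$.

\subsection{Reduction from corank zero}
Let $k\ge1$ and again write $A=Y/\tau$. Consider the closed subvariety
\[
\Sigma=\{(Y,v,w)\in\fx\times\bV:\ wA^iv=0\text{ for }0\le i\le k-2,\quad wA^{k-1}v=1\}.
\]
Its equations are submersive, since $w,\dots,wA^{k-1}$ are linearly independent on it.

\begin{lemma}\label{lem:slice}
The map $(g,Y)\mapsto g^{-1}(Y,\bz_1)$ identifies $H\bs(G\times(e+\fx_{\ge-1}))$ with $\Sigma$. For an $n$-dimensional hermitian space which does not contain $Z$, the set $\Sigma$ is empty.
\end{lemma}

\begin{proof}
Let $Y\in e+\fx_{\ge-1}$. Counting weights gives $(Y,\bz_1)\in\Sigma$. If the weight of $z_i$ is at least that of $W$, then $A^{i-1}z_1\equiv z_i$ modulo $z_1,\dots,z_{i-1}$. If it is at most that of $W$, then $z_k^*A^{k-i}\equiv z_i^*$ modulo $z_{i+1}^*,\dots,z_k^*$. The subgroup of $G$ which fixes all these residue classes is $H$. This proves injectivity.

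Let $(Y,v,w)\in\Sigma$. The matrix $(wA^{i+j}v)_{0\le i,j<k}$ is symmetric and antitriangular, with entries in $F$ and ones on the antidiagonal. So $V=Z_1\oplus W_1$, where $Z_1$ is spanned by the $A^iv$ and $W_1$ is the common kernel of the $wA^i$, for $i<k$. By Gram--Schmidt there are monic $q_i\in F[T]$ of degree $i-1$ with $wq_i(A)q_j(A)v=\delta_{i+j,k+1}$. This proves the last assertion. By Witt's theorem some $g\in G$ maps $q_i(A)v$ to $z_i$ and $W_1$ to $W$. It maps $(v,w)$ to $\bz_1$. Since $AW_1\subset W_1+Ev$, we have $gYg^{-1}\in e+\fx_{\ge0}$. The argument also applies over $\overline F$, so the map is an isomorphism of varieties.
\end{proof}

Let $\cE$ be any representation of $\wt G$, and let $\cE_R$ denote its coinvariants for the action of $R$ twisted by $\xi$. For $\phi\in\cS(\bV,\cE)$ and $g\in G$ put $\phi_g=g\cdot\phi(g^{-1}\bz_1)$. The case of interest is $\cE=\cS(X)$, with translations twisted by $\mu$. Then $\phi_g=(g\phi)(\cdot,\bz_1)$ and $\cE_R=\cM$. Call $g$ \emph{reduced} if $\|g\|\le2\inf_{h\in H}\|hg\|$.

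\begin{lemma}\label{lem:decay}
Let $p$ be a continuous seminorm on $\cE$ which vanishes on $\xi(u)ux-x$ for all $u\in\wt N'$ and $x\in\cE$. If $F$ is $p$-adic, then $p(\phi_g)=0$ for reduced $g$ outside a compact set depending only on $\phi$. If $F=\R$, then for every $d$ there is a continuous seminorm $q$ with $p(\phi_g)\le\|g\|^{-d}q(\phi)$ for all reduced $g$.
\end{lemma}

\begin{proof}
Put $l_0(g)=\inf\{\|g^{-1}Yg\|:Y\in e+\fx_{\ge-1}\}$ and $l(g)=1+l_0(g)+\|g^{-1}\bz_1\|$, using vector space norms. By Lemma~\ref{lem:slice}, the reduced $g$ with $l(g)$ bounded form a bounded set. If $F=\R$ all the data are semialgebraic, so $\|g\|\ll l(g)^C$ for reduced $g$.

The annihilator of $\fx_{\ge-1}$ is $\fx_{\ge2}$. So there is $Y\in g^{-1}\fx_{\ge2}g$ of norm at most one such that $c=\tr(e\,gYg^{-1})$ satisfies $|c|\gg l_0(g)$. Modulo the kernel of $p$ we have $g\,u(tY)x=\psi(-ct)gx$ for $t\in F$ and $x\in\cE$. In the $p$-adic case $u(tY)$ fixes all values of $\phi$ for small $t$, so $p(\phi_g)=0$ unless $l(g)$ is bounded. In the real case we differentiate $d$ times at $t=0$ and use the decay of $\phi$. This gives $p(\phi_g)\le\|g\|^{C'}l(g)^{-d}q(\phi)$, with $C'$ independent of $d$.
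\end{proof}

Since $H$ fixes $\bz_1$, we obtain a continuous $G$-invariant map
\[
\cR:\cS(\bV,\cE)\to\cE_R,\qquad\cR\phi=\int_{H\bs G}\phi_g\rd g .
\]

\begin{remark}\label{rem:weights}
On the linear side, Lemmas~\ref{lem:slice} and~\ref{lem:decay} and their proofs remain valid if $W$ is given the weight of any $z_j$ instead of the weight $0$.
\end{remark}

We study $\cR$ by induction on $k$. For $k\ge2$ let $V_1$ be spanned by $W$ and $z_2,\dots,z_{k-1}$. The subscript $1$ marks the objects attached to $W\subset V_1$; for $k\geq 3$ the role of $\bz_1$ is played there by $\bz_2$. The stabilizer of $\bz_1$ is $G_1S$, where $S$ is a Heisenberg group. For $\bv\in\bV_1$ and $t\in F$ put
\[
Y_{\bv,t}=\tau(z_1\otimes w+v\otimes z_k^*+t\,z_1\otimes z_k^*).
\]
The elements $u(Y_{\bv,t})$ represent $S\bs\wt S$. If $k\ge3$, then $R=\wt S\rtimes R_1$ and
\begin{equation}\label{eq:xi}
\xi(u(Y_{\bv,t}))=\psi(\tau^2(\bv,\bz_2)).
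\end{equation}

\begin{lemma}\label{lem:onto}
The map $\cR$ is surjective.
\end{lemma}

\begin{proof}
Let $x\in\cE$. Choose $\phi$ so that $g\mapsto\phi_g$ is $x$ times a bump function on a small transversal to $G_1S$, and vanishes away from the translates of this transversal. For $k\le2$ we use the stabilizer $H$ in place of $G_1S$, and get $\cR\phi=x$. For $k\ge3$ we see that $\int_{H_1\bs G_1}gx\rd g$ lies in the image of $\cR$.

Given $\Theta\in\cS(\bV_1,\cE)$, take $x=\int_{\bV_1}u(Y_{\bv,0})(\cF^{-1}\Theta)(\bv)\rd\bv$. This construction commutes with $G_1$. By~\eqref{eq:xi}, $gx$ and $\Theta_g$ have the same image in $\cE_R$ for $g\in G_1$. So the image of $\cR$ contains the image of $\cR_1\Theta$ under $\cE_{R_1}\to\cE_R$. We conclude by induction, applied to the restriction of $\cE$ to $\wt G_1$.
\end{proof}

\subsection{Local transfer}

\begin{prop}\label{prop:R}
There is a constant $c\ne0$ such that $\phi'\leftrightarrow(\phi^V)$ on $X\times\bV$ implies
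\[
\cR\phi'\leftrightarrow\bigl(c\,\varepsilon(W)^{k-r-1}\cR\phi^{Z\oplus W}\bigr)_W .
\]
\end{prop}

\begin{proof}
For $k=1$ we have $O((s,\bz_1),\cR\phi)=O((s,\bz_1),\phi)$, and there is nothing to prove. Let $k\ge2$ and fix $a_1\in E^\times$. Let $\sigma$ send $z_1$ to $a_1z_k$ and $z_k$ to $\bar a_1^{-1}z_1$, and put
\[
s(s_1,\bv,t)=u(Y_{\bv,t})\cdot(\sigma\oplus s_1).
\]
Together with conjugation by $S$, this identifies $S\times X_1\times\bV_1\times F$ with $X^{a_1}=\{s\in X:z_k^*sz_1=a_1\}$. Put $\psi_k(t)=\psi(-\tau^2t)$ if $k=2$, and $\psi_k=1$ otherwise. Define $\cQ:\cS(X^{a_1})\to\cS(X_1\times\bV_1)$ by
\[
\cQ\varphi(s_1,\bv)=\int_S\int_F\varphi\bigl(x\,s(s_1,\bv,t)\,x^{-1}\bigr)\psi_k(t)\rd t\rd x .
\]
Write $\gamma=(a_1,\gamma_1)$. If $k=2$ then $O(\gamma,\varphi)\doteq O(\gamma_1,\cQ\varphi)$. If $k\ge3$ then~\eqref{eq:xi} gives $O(\gamma,\varphi)\doteq O(\gamma_1,(\cF\cQ\varphi)(\cdot,\bz_2))$.

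The subvariety $\{wv=0,\ wsv=a_1\}$ of $X\times\bV$ is closed and equals $G\times^{G_1S}X^{a_1}$. Let $\varphi\in\cS(X^{a_1})$ represent the Frobenius descent of the restriction of $\phi$, and put $\phi_1=\cQ\varphi$. Then
\begin{equation}\label{eq:step}
O((s_1,\bv),\phi_1)=\int_FO\bigl((s(s_1,\bv,t),\bz_1),\phi\bigr)\psi_k(t)\rd t .
\end{equation}
Integrating over $H\bs G$ in stages, which Lemma~\ref{lem:decay} allows, we find
\begin{equation}\label{eq:recursion}
O(\gamma,\cR\phi)\doteq
\begin{cases}O(\gamma_1,\phi_1),&k=2,\\ O(\gamma_1,\cR_1\cF\phi_1),&k\ge3.\end{cases}
\end{equation}

We compare transfer factors in~\eqref{eq:step}. The element $s=s(s_1,\bv,t)$ is conjugate to $\tilde s=(\sigma\oplus s_1)\exp Y_{\bv,t}$ by a unipotent matrix fixing $\bz_1$. We have $z_k^*\tilde s\equiv a_1(z_1^*+\tau w)$ modulo $z_k^*$. For $j\ge2$ we have $z_k^*\tilde s^j\equiv a_1\tau ws_1^{j-1}$ modulo the preceding covectors. Hence
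\[
\Delta(s,z_k^*)=\pm a_1^{n-1}\tau^{n-2}\det s_1\,\Delta(s_1,w),\qquad\det s=-(a_1/\bar a_1)\det s_1 .
\]
This and the same computation for vectors show that $(s,\bz_1)$ is regular semisimple whenever $(s_1,\bv)$ is. Since $\mu(\bar a_1)=\mu(a_1)^{-1}$, they also give $\Omega(s,\bz_1)\doteq\mu_n(a_1)^{-1}\Omega(s_1,\bv)$.

An isomorphism which matches two points $(s_1,\bv)$, extended by the identity on $z_1$ and $z_k$, matches the corresponding points $(s,\bz_1)$ for every $t$. So~\eqref{eq:step} shows that $\mu_n(a_1)^{-1}\phi_1'$ matches a constant multiple of $(\phi_1^V)$, the constant being independent of $a_1$. For $k=2$ we are done by~\eqref{eq:recursion}. For $k\ge3$ we apply Theorem~\ref{thm:known}(2), which contributes $\varepsilon(V_1)\doteq\varepsilon(W)$, and then the induction hypothesis.
\end{proof}

\begin{theorem}\label{thm:transfer}
In every corank, all test functions $f'$ and all collections $(f^W)$ are transferable.
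\end{theorem}

\begin{proof}
For $k=0$ this follows from Theorems~\ref{thm:known}(1) and~\ref{thm:real}. For $k\ge1$, lift the given functions through $\cR$ by Lemma~\ref{lem:onto}, taking $\phi^V=0$ if $V$ does not contain $Z$. Transfer the lifts and apply Proposition~\ref{prop:R}.
\end{proof}

\part{Spectral characterizations of matching}

\section{Preliminaries on the spectral comparison}

\subsection{Representations}\label{subsec:reps}
Let $\cT$ be the space of tempered $L$-parameters of $\U(n)\times\U(m)$. We identify a parameter with its base change $\Pi$ to $\GL_n(E)\times\GL_m(E)$. Let $\mathrm d\Pi$ be the measure with density $|\gamma^*(0,\cdot,\mathrm{Ad},\psi)|/|S_\cdot|$ of~\cite{BP21b}. It has full support. By~\cite[Theorem~3]{BP21b}, integration against the Plancherel measure of $\U(V)\times\U(W)$ is $\int_\cT\sum_{\BC(\pi)=\Pi}(\cdots)\rd\Pi$.

A representation $\pi$ is distinguished if $\Hom_H(\pi\widehat\otimes\omega,\C)\ne0$. We use two known results.
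\begin{itemize}
\item For irreducible $\pi$ and $\Pi$, the spaces $\Hom_H(\pi\widehat\otimes\omega,\C)$ and $\Hom_{\wt H}(\Pi\widehat\otimes\nu,\C)$ have dimension at most one~\cite{GGP,JSZ,LS}.
\item For each $\Pi\in\cT$ there is at most one pair $(W,\pi)$ with $\pi$ distinguished and $\BC(\pi)=\Pi$. This is part of the local GGP conjecture~\cite{BP20,GI,XueFJ}.
\end{itemize}

Let $\fZ_V$ be the Bernstein center of $\GL_n(E)$ if $F$ is $p$-adic, and the center of the enveloping algebra of the real group $\GL_n(\C)$ if $F=\R$. Define $\fZ_W$ likewise and put $\fZ=\fZ_V\otimes\fZ_W$. As an algebra of functions on $\cT$, it is closed under complex conjugation, and countably many of its elements separate points. It contains a function $z_0\ge1$ with $z_0^{-1}\in L^2(\cT)$.

The algebra $\fZ$ acts on test functions on both sides, commuting with $\cG$. On the unitary side the action is characterized by $\pi(zf)=z(\BC(\pi))\pi(f)$. It exists because the Langlands correspondence is compatible with infinitesimal characters and with cuspidal supports; for the latter see~\cite{Moe,AMS}.

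\subsection{An estimate}
Let $t\in F^\times$ act on the part of $V$ of weight $i$ by $t^i$. This element of $G$ normalizes $H$ and centralizes $G_W$. Put $\nu_t(h)=\nu(tht^{-1})$. The next lemma is a variant of~\cite[Lemma~6.5.1]{BP20}, whose proof we follow.

\begin{lemma}\label{lem:estimate}
Let $\theta$ be a compactly supported function on $F^\times$, locally constant if $F$ is $p$-adic and of class $C^1$ if $F=\R$. For $\Phi,\Phi'\in\nu$ put $c(h)=\int\theta(t)\langle\nu_t(h)\Phi,\Phi'\rangle\rd t$. Then for every $d$ the integral $\int_{\wt H}\Xi^\cG(h)\varsigma(h)^d|c(h)|\rd h$ is bounded by a product of continuous seminorms of $\Phi$ and $\Phi'$.
\end{lemma}

\begin{proof}
Write $h=uh_0$ with $u\in\wt N$ and $h_0\in\wt G_W$. Fix a large $C$ and consider first the range $\|u\|\le\|h_0\|^C$. By Harish-Chandra's bound for the constant term of $\Xi$, the integral of $\Xi^\cG\varsigma^d$ over these $u$ is $\ll\Xi^{\wt G_{V_0}}(h_0)\Xi^{\wt G_W}(h_0)\varsigma(h_0)^{d'}$. For $k$ odd this is integrable, by the convergence of tempered periods in corank one. For $k$ even, the Cartan decomposition and the Schr\"odinger model give $|c(uh_0)|\ll\|h_0\|^{-\epsilon}$ uniformly in $u$. This suffices, because $\Xi^2\varsigma^{d'}\|\cdot\|^{-\epsilon}$ is integrable.

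In the remaining range we may lose a fixed power of $\|h_0\|$. Put
\[
\varpi(u)=1+|\tr e(\log u_1-\log u_2)|+\|y\|,
\]
where $y$ is the part of $\log u$ of weight one. Matrix coefficients of the Heisenberg group are Schwartz functions of $y$. Integration by parts in $t$, or local constancy in the $p$-adic case, therefore gives $|c(uh_0)|\ll\|h_0\|^{C'}\varpi(u)^{-1}$. As $C$ is arbitrarily large, it is enough to show that $\int_{\wt N}\Xi(u)\|u\|^\epsilon\varpi(u)^{-1}\rd u$ is finite for some $\epsilon>0$.

The group $\wt N$ is the unipotent radical of a parabolic subgroup. We may average $\varpi^{-1}$ under conjugation by a compact neighbourhood of $1$ in its Levi factor. The conjugates of the linear forms occurring in $\varpi$ span a space containing all coordinates of the image $\bar u$ of $u$ in $\wt N^{\mathrm{ab}}$. A small negative power of a nonzero polynomial is locally integrable, so the average is $\ll(1+\|\bar u\|)^{-\delta}$ for some $\delta>0$. Finally, $\int\Xi(u)\|u\|^\epsilon(1+\|\bar u\|)^{-\delta}\rd u$ converges for small $\epsilon$, on the unipotent radical of any parabolic subgroup of a reductive group~\cite[Appendix~B.3]{BP20}.
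\end{proof}

As in~\cite[Proposition~7.1.1]{BP20} and~\cite{BLX3}, it follows that $\varphi\mapsto\int_{\wt H}\varphi(h)\langle\nu(h)\Phi,\Phi'\rangle\rd h$ extends continuously from $\cS(\cG)$ to $\cC^w(\cG)$. We denote the extension by $\int^*$. By density, averaging it over the $\nu_t$ against $\theta$ gives the convergent integral $\int_{\wt H}\varphi\,c$.

For a tempered unitary representation $\mathcal K$ of $\cG$ we thus get a hermitian form
\[
B_{\mathcal K}(x,x')=\int^*_{\wt H}\langle hx,x'\rangle\rd h\qquad\text{on }\mathcal K^\infty\widehat\otimes\nu,
\]
invariant under $\wt H$ in each variable. By~\cite{CHH} it is bounded by Sobolev norms, uniformly in $\mathcal K$. So it commutes with direct integrals. In the $p$-adic case a Sobolev norm means the Hilbert norm, times a constant depending on the level. The same remarks apply to $H\subset\U(V)\times\U(W)$ and $\omega$.

\section{Local spherical characters}\label{sec:characters}

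\subsection{The unitary groups}
For a tempered representation $\pi$ of $\U(V)\times\U(W)$ put
\[
J_\pi(f_0\otimes\Phi_1\otimes\overline{\Phi_2})=\int^*_H\tr(\pi(h)\pi(f_0))\langle\omega(h)\Phi_1,\Phi_2\rangle\rd h .
\]
This extends to a continuous $\wt H$-invariant form on test functions, which vanishes unless $\pi$ is distinguished. The function $\Pi\mapsto\sum_{\BC(\pi)=\Pi}J_\pi(f)$ is continuous on $\cT$. Indeed the direct sum of a packet is a sum of representations induced from discrete series, and their matrix coefficients vary continuously in $\cC^w$, cf.~\cite[\S\S5.3--5.4]{BLX2}.

By multiplicity one, the form on $\pi\widehat\otimes\omega$ defined by $\int_H^*$ has rank at most one. Therefore
\begin{equation}\label{eq:BU}
B_{\pi\boxtimes\bar\pi}(\pi(f),\pi(f))=|J_\pi(f)|^2 .
\end{equation}

\subsection{The linear groups}
Order a basis of $V$ by listing a basis of $W$ first, and then $z_1,\dots,z_k$. Let $U\subset G$ and $U_W\subset G_W$ be the upper triangular unipotent subgroups, and put $\xi_U(u)=\psi^E(\sum u_{i,i+1})$ on $\wt U$. Realize $\Pi\in\cT$ in its Whittaker model for $\xi_U^{-1}\boxtimes\xi_U$. For $k\ge1$ put
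\[
\lambda(\sW\otimes\Phi)=\int_{(\wt U\cap\wt H)\bs\wt H}\sW(h)\,(\nu(h)\Phi)(0)\rd h,
\]
where the evaluation at $0$ is omitted if $k$ is odd. This is the Rankin--Selberg integral of~\cite{JPSS,Liu} at the central point. For $k=0$ we take the Rankin--Selberg functional of~\cite[\S6.2]{BLX2}. In all cases $\lambda$ is $\wt H$-invariant and nonzero on $\Pi\widehat\otimes\nu$.

We record the standard estimate behind its convergence. Let $\sW$ be a Whittaker function of class $\cC^w$ on $\GL_n(E)$. Let $x\in\Hom(\cW,\langle z_1,\dots,z_j\rangle)$ with $j<k$, and let $h\in\GL_m(E)$ have Iwasawa torus part $a$. Then for some $d_0$ and all $d$,
\begin{equation}\label{eq:gauge}
|\sW(h(1+x))|\ll(1+\|x\|)^{-d}\,\delta_m(a)^{1/2}|\det a|_E^{k/2}\varsigma(a)^{d_0}\prod_i(1+|a_i|)^{-d},
\end{equation}
continuously in $\sW$, where $\delta_m$ is the modulus character of the Borel subgroup of $\GL_m(E)$. For $x=0$ this is~\cite[Lemma~2.4.3]{BP21b}. Right translation by $1+y\otimes z_{j+1}^*$ multiplies $\sW(h(1+x))$ by $\psi^E(-x_jy)$, where $x_j$ is the last row of $x$. This gives the decay in $x_j$, and the other rows follow by induction on $j$. By~\eqref{eq:gauge}, $\lambda$ converges and is continuous on Whittaker functions of class $\cC^w$.

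Let $\beta$ be the Flicker--Rallis functional. It is the integral of $\sW$ against $\eta^{n-1}\boxtimes\eta^{m-1}$ over the mirabolic subgroups of $G_V\times G_W$, modulo $U\times U_W$. Put
\[
f_\Pi=\sum_\sW\overline{\beta(\sW)}\,\Pi(f)\sW,\qquad I_\Pi(f)=\lambda(f_\Pi),
\]
where $\sW$ runs over an orthonormal basis for the Kirillov inner product. Then $I_\Pi\ne0$. For $\varphi\in\cS(X_V)$ put $\Wh(\varphi)=\int_{U\bs\wt U}\xi_U(u)\varphi(u^{-1}\cdot1)\rd u$, and define $\Wh^-$ on $\cS(X_W)$ in the same way with $\xi_U^{-1}$.

We use the following results of~\cite[Theorem~2, \S2.14, Corollary~3.5.1]{BP21b}; see also~\cite[\S\S6.2, 6.4]{BLX2}. Up to a constant, $f\mapsto(f_\Pi)$ identifies $L^2(X_V\times X_W)$ with $\int^\oplus_\cT\Pi\rd\Pi$. The map $\Pi\mapsto f_\Pi$ is Schwartz with values in $\cC^w$, continuously in $f$, and
\begin{equation}\label{eq:limit}
\int_\cT f_\Pi(g)\rd\Pi\doteq(\Wh\otimes\Wh^-)(gf),\qquad g\in\cG .
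\end{equation}
In particular $I_\Pi(f)$ is continuous in $\Pi$. By multiplicity one there is a measurable real function $b$ on $\cT$ such that
\begin{equation}\label{eq:BGL}
B_\Pi(x,x)=b(\Pi)|\lambda(x)|^2 .
\end{equation}

\subsection{Unipotent orbital integrals}
For $\phi\in\cS(X\times\bV)$ put
\[
\phi_\natural(Y,\bv)=\alpha(Y)\frac{\Omega(\fc(Y),\bv)}{\Omega(Y,\bv)}\phi(\fc(Y),\bv),\qquad
\Lambda(\phi)=\int_\Sigma\Omega\,\widehat{\phi_\natural}.
\]
Here $\alpha$ is a fixed cutoff function of the characteristic polynomial, with small support and equal to one on nilpotent elements. The measure on $\Sigma$ is the Leray measure of its equations. For $k=0$ we put $\Sigma=\fx\times\bV$ and $\cR=\cF$; then Lemma~\ref{lem:onto} and Proposition~\ref{prop:R} still hold, by Theorem~\ref{thm:known}.

\begin{prop}\label{prop:unipotent}
\leavevmode
\begin{enumerate}
\item If $\phi'\leftrightarrow(\phi^V)$, then $\Lambda(\phi')\doteq\sum_W\varepsilon(W)^{n-1}\Lambda(\phi^{Z\oplus W})$.
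\item On the unitary side, $\Lambda(\phi)\doteq\int_\cT\sum_{\BC(\pi)=\Pi}J_\pi(\cR\phi)\rd\Pi$.
\item On the linear side, $\Lambda(\phi)\doteq\int_\cT I_\Pi(\cR\phi)\rd\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On both sides, the quotient measure of $\fx\times\bV$ is the same multiple of Lebesgue measure in the coefficients of the characteristic polynomial and the $wA^iv$, $i<n$; cf.~\cite[Lemma~5.1]{BLX2}. The irreducible variety $\Sigma$ is the preimage of an affine subspace. It meets the regular semisimple locus: take $w(T-A)^{-1}v$ to be a quotient of coprime monic polynomials of degrees $m$ and $n$. So $\Lambda(\phi)$ is the integral of $\Omega\,O(\cdot,\widehat{\phi_\natural})$ over this subspace. Now use Theorem~\ref{thm:known}(2) and Lemma~\ref{lem:slice}.

For $k=0$, parts (2) and (3) are~\cite[Lemma~6.4 and \S\S6.3--6.4]{BLX2}. Let $k\ge1$ and choose $f$ with $f^\flat=\cR\phi$.

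(2) By Plancherel inversion the right side is
\[
\int_{H\bs\wt H}\ell_0((hf)(1,1))\rd h\doteq\int_{N'}f^\flat(u)\psi(-\tr eu)\rd u
\doteq\int_{H\bs G}\int_{\fx_{\ge2}}(g\phi_\natural)(Y,\bz_1)\psi(-\tr eY)\rd Y\rd g .
\]
By Fourier inversion the inner integral is the integral of $(g\widehat{\phi_\natural})(\cdot,\bz_1)$ over $e+\fx_{\ge-1}$. Lemma~\ref{lem:slice} finishes the proof. The Jacobian is constant, being an invertible regular function on an affine space.

(3) For $1\le j\le k-r$ let $N^{(j)}$ be the group $N=N'$ obtained by giving $W$ the weight of $z_j$. Put
\[
\Wh_j(\varphi)=\int_{\Hom(\cW,\langle z_1,\dots,z_{j-1}\rangle)}\Wh((1+x)\varphi)\rd x,\qquad
L_j=\int_{U_WN^{(j)}\bs G}\Wh_j(\phi_g)\rd g .
\]
The form $\Wh_j$ transforms by $\xi^{-1}$ under $\wt N^{(j)}$. The modulus of $h\in G_W$ on $N^{(j)}$ is $|\det h|_F^{k+1-2j}$, and
\begin{equation}\label{eq:seminorm}
\int_{U_W\bs G_W}|\Wh_j(h\varphi)|\,|\det h|_F^{2j-k-1}\rd h\le\int_{U_W\bs G_W}\int|\Wh(h(1+x)\varphi)|\,|\det h|_F^{1-k}\rd x\rd h .
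\end{equation}
The right side is a continuous seminorm, by~\eqref{eq:limit} and~\eqref{eq:gauge}. Apply Lemma~\ref{lem:decay} and Remark~\ref{rem:weights} to the left side. This shows that $L_j$ converges absolutely. We prove that $\Lambda(\phi)\doteq L_1\doteq\dots\doteq L_{k-r}\doteq\int_\cT I_\Pi(f)\rd\Pi$.

Let $e_U$ be $\tau$ times the lower shift matrix. Let $\mathfrak b\supset\mathfrak n$ be the upper and strictly upper triangular matrices in $\fx$. Substituting $u^{-1}=1+Y/2$ in the definition of $\Wh$ gives
\[
\Wh(\phi_g)\doteq\int_{\mathfrak n}(g\phi_\natural)(Y,\bz_1)\psi(-\tr e_UY)\rd Y\doteq\int_{e_U+\mathfrak b}(g\widehat{\phi_\natural})(Y,\bz_1)\rd Y .
\]
Consider a point of $\Sigma$ with $w$ cyclic. Some $g\in G$, unique modulo $U$, brings it to the form $w=z_k^*$, $Y\in e_U+\mathfrak b$. The equations of $\Sigma$ then say that $v\in z_1+W$. This is the $U$-orbit of $z_1$, and the stabilizer is $U_WN^{(1)}$. On $(e_U+\mathfrak b)\times\{\bz_1\}$ the factor $\Omega$ is constant, and so is the Jacobian, as before. Hence $L_1\doteq\Lambda(\phi)$.

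Next put $u_+(x)=1+z_j\otimes x$ and $u_-(y)=1+y\otimes z_{j+1}^*$. For $x\in W^*$ and $y\in W$, these represent the cosets of $N^{(j)}$ and of $N^{(j+1)}$ respectively in the group $N^{(j)}N^{(j+1)}$. The commutator relation gives
\[
\Wh_{j+1}(u_-(y)\varphi)=\int_{\cW^*}\Wh_j(u_+(x)\varphi)\psi^E(-xy)\rd x ,
\]
and the integrand is Schwartz by~\eqref{eq:gauge}. The annihilator of $W$ in $\cW^*$ is $W^*$, so
\[
\int_W\Wh_{j+1}(u_-(y)\varphi)\rd y\doteq\int_{W^*}\Wh_j(u_+(x)\varphi)\rd x .
\]
Hence $L_{j+1}\doteq L_j$.

Finally, the bound used for~\eqref{eq:seminorm} shows that
\[
\Lambda^\flat(\varphi)=\int_{(\wt U\cap R)\bs R}\Wh(\rho\varphi)\rd\rho=\int_{U_WN^{(k-r)}\bs H}\Wh_{k-r}(h\varphi)\rd h
\]
converges absolutely and is a continuous form on $\cM$. Clearly $\Lambda^\flat(\cR\phi)=L_{k-r}$. Also $\Lambda^\flat(f^\flat)$ is the absolutely convergent integral of $\Wh(\ell_0((hf)(\cdot,1)))$ over $(\wt U\cap R)\bs\wt H$. Integrate first over $(\wt U\cap R)\bs(\wt U\cap\wt H)$. The factor $U_W\bs\wt U_W$ produces $\Wh^-$. For $k$ even, the remaining factor turns $\ell_0$ into evaluation at $0$, by~\eqref{eq:ell} and Fourier inversion. What is left is $\lambda$ applied to the right side of~\eqref{eq:limit}. This proves~(3).
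\end{proof}

\section{Local relative trace formulae}

\subsection{The two trace formulae}
Let $\cA$ be the set of classes of regular semisimple data on the linear side. Matching identifies it with the disjoint union of the analogous unitary sets $\cA^W$. On the open Bruhat cell the measure of $X_V$ is $\mathrm du\rd^*a\rd s_0$, with the same measure $\mathrm d^*a$ on both sides. We give $\cA$ the product of $\mathrm d^*a$ and the quotient measure in $(s_0,\bv)$, which is also the same on both sides.

\begin{prop}\label{prop:trace}
On the unitary and the linear side respectively,
\[
\int_{\cA^W}|O(\gamma,f)|^2\rd\gamma\doteq\int_\cT\sum_{\BC(\pi)=\Pi}|J_\pi(f)|^2\rd\Pi,\qquad
\int_\cA|O(\gamma,f)|^2\rd\gamma\doteq\int_\cT|I_\Pi(f)|^2b(\Pi)\rd\Pi ,
\]
with positive constants.
\end{prop}

\begin{proof}
Put $T(f)=B_{L^2(X_V\times X_W)}(f,f)$. By the Plancherel formulae, \eqref{eq:BU} and~\eqref{eq:BGL}, the right sides are positive multiples of $T(f)$. Denote the left sides by $\|O(f)\|^2$. For $k\le1$ the relation $T(f)\doteq\|O(f)\|^2$ is the geometric expansion of the known local trace formulae~\cite[\S7]{BLX2}, \cite[\S1.2]{BP21b}, and all integrals converge absolutely.

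In general, first take $f$ in the algebraic tensor product. Let $T_t$, $O_t$ and $f_{a,t}$ be defined with $\nu_t$ in place of $\nu$, and let $\theta\ge0$ be as in Lemma~\ref{lem:estimate}. The absolute value of a Schwartz function on $X_V\times X_W$ is dominated by a Schwartz function, whose matrix coefficients are $O(\Xi)$. So by that lemma, $\int\theta(t)T_t(f)\rd t$ is an absolutely convergent integral over $\wt H\times X_V\times X_W$, with the integration in $t$ innermost. Restrict it to the open cell and integrate over the two copies of $\wt N$. We get
\[
\int\theta(t)T_t(f)\rd t=\int_{(E^\times)^r}\int\theta(t)\int_{\wt G_W}\langle hf_{a,t},f_{a,t}\rangle\rd h\rd t\rd^*a\doteq\int\theta(t)\|O_t(f)\|^2\rd t .
\]
The last step uses the case $k\le1$, \eqref{eq:cell} and Tonelli's theorem. As $\theta$ is arbitrary, transport of structure gives $T(tf)\doteq\|O(tf)\|^2$ for almost all $t$, where $t$ acts on $X_V$.

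Letting $t\to1$ and using Fatou's lemma, we obtain $\|O(f)\|^2\ll T(f)$. By Fatou's lemma again this holds for every test function. So $f\mapsto O(f)$ is continuous with values in $L^2$, and the equality at $t=1$ follows for all $f$ by continuity.
\end{proof}

\begin{lemma}\label{lem:separation}
We have $b\ge0$ almost everywhere. Let $D$ be a measurable function on $\cT$ with $|D|\le(1+\sqrt{|b|})|zx|$ for some $z\in\fZ$ and $x\in L^2(\cT)$. If $\int_\cT D(\Pi)I_\Pi(f')\rd\Pi=0$ for all $f'$, then $D=0$ almost everywhere.
\end{lemma}

\begin{proof}
Fix $\Phi\in\nu$. For $\sW\in\Pi$, the number $(1+\sqrt{|b(\Pi)|})|\lambda(\sW\otimes\Phi)|$ is bounded by a Sobolev norm of $\sW$, uniformly in $\Pi$. For the second summand this follows from~\eqref{eq:BGL}. For the first, $\sW\otimes\overline\sW$ is a fixed multiple of the regularized Whittaker integral of the matrix coefficient of $\sW$, and that integral is continuous on $\cC^w(\cG)$~\cite[\S2.14]{BP21b}.

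Consequently $\int b\,|I_\Pi(f_0\otimes\Phi)|^2\rd\Pi$ and $\int D\,I_\Pi(f_0\otimes\Phi)\rd\Pi$ are continuous in $f_0\in L^2(X_V\times X_W)^\infty$. Schwartz functions are dense in this space, because they form an invariant subspace which is dense in $L^2$. So the first integral is always nonnegative and the second always vanishes. The space of smooth vectors is stable under multiplication by $L^\infty(\cT)$ on the spectral side. Hence for each $f_0$ and $\Phi$ the two integrands are respectively nonnegative and zero almost everywhere. Since $I_\Pi\ne0$ for every $\Pi$, countably many choices of $f_0\otimes\Phi$ give the lemma.
\end{proof}

\subsection{Action of the centers}

\begin{prop}\label{prop:center}
If $f'\leftrightarrow(f^W)$ and $z\in\fZ$, then $zf'\leftrightarrow(zf^W)$.
\end{prop}

\begin{proof}
\emph{Corank one.} By~\cite[Theorem~4]{BP21b} and~\cite[Lemma~4.9]{BPLZZ}, there are constants $\kappa_W$ such that matching is equivalent to the identities $\kappa_WJ_\pi(f^W)=I_{\BC(\pi)}(f')$ for all $W$ and all distinguished tempered $\pi$. These identities are stable under $\fZ$.

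\emph{Corank zero, $z\in\fZ_V$.} Here $z$ acts on $\cS(X\times\bV)$ through the variable in $X$. For $c\in F^\times$, restriction to $\{wv=c\}$ and Frobenius descent produce test functions of corank one, for the hermitian forms divided by $c$. This operation commutes with $z$ and preserves orbital integrals. So the required equalities hold where $wv\ne0$, and by continuity they hold everywhere.

\emph{Corank zero, $z\in\fZ_W$.} The involution $(\iota f)(s,s')=f(s',s)$ exchanges $\fZ_V$ and $\fZ_W$. It suffices to find constants $c_W$ such that $f'\leftrightarrow(f^W)$ implies $\iota f'\leftrightarrow(c_W\iota f^W)$; then necessarily $c_W^2=1$. By continuity we may work where $\det(s-1)\ne0$, after inserting a cutoff function of the characteristic polynomial. Put
\[
C=(s+1)(s-1)^{-1},\qquad Q(\bv)=-\tfrac12\tau^3wCv,\qquad\chi(s)=\mu(\det(s-1))^{-1}|\det(s-1)|_E^{-1/2}.
\]
Let $g=(s,1)$ on the unitary side and $g=\tau(C+1)$ on the linear side. Then $g$ maps $(s^{-1},1)$ to $(1,s)$. Substitute $gh$ for $h$ in
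\[
O((s,\bv),\iota f)=\int_{\wt G}\ell_\bv((hf)(1,s))\rd h .
\]
We find that $\iota f$ has the orbital integrals of $s\mapsto\mu_m(g)^2\nu(g)f^\flat(s^{-1},\cdot)$, where $\nu$ is identified with $\cS(\bV)$. On the linear side $\mu_m(g)^2=\mu_m(\det s)$ and $\Omega(s^{-1},\bv)\doteq\mu_m(\det s)\Omega(s,\bv)$. So it remains to treat the operator $\nu(g)$.

We claim that on each side, with a constant $c$ depending only on the space,
\begin{equation}\label{eq:kernel}
(\nu(g)\Phi)(\bv)=c\,\chi(s)\int_\bV\Phi(\bv')\,\psi\bigl(Q(\bv)+Q(\bv')+\tau^2(\bv^\sharp,\bv')\bigr)\rd\bv'.
\end{equation}
Here $\bv^\sharp=\frac12(\tau(C-1)v,\ \tau w(C+1))$ on the unitary side, and $\bv^\sharp=\frac12(v,\ \tau^2w(C^2-1))$ on the linear side. On the unitary side we have
\[
\omega(\exp Y_\bv)\omega(\exp Y_{\bv'})=\psi\bigl(\tfrac12\tau^3(wv'-w'v)\bigr)\omega(\exp Y_{\bv+\bv'}),\qquad
\omega(s)=c\,\chi(s)\int_\bV\psi(Q(\bv))\omega(\exp Y_\bv)\rd\bv .
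\]
In the second formula, $Q$ is forced by the intertwining relation with the Heisenberg group, and the scalar is given by the splitting attached to $\mu^{-1}$~\cite{Kud}. Inserting both in~\eqref{eq:ell} gives~\eqref{eq:kernel}. On the linear side, make the substitution $(x+\tau w/2)g=x'+\tau w'/2$ in~\eqref{eq:ell}, that is,
\[
2x=w'-\tau wC,\qquad 2x'=\tau w'C-\tau^2w(C^2-1).
\]
After Fourier inversion the phase is $\tau^2(xv-x'v')$, which is the phase in~\eqref{eq:kernel}. The scalar is $\mu(\det g)^{-1}|\det g|_E^{1/2}\doteq\chi(s)$, because $\mu(\det(s-1))^2=\mu(\det(-s))$. This proves the claim.

Multiplication by $\chi$ or $\psi(Q)$ preserves matching. So does the Fourier transform, up to constants, by Theorem~\ref{thm:known}(2). The substitution $\bv\mapsto\bv^\sharp$ replaces $ws^iv$ by $\frac14\tau^2ws^i(C^2-1)v$ on both sides. It changes $\Omega$ by a constant, since $\det(\tau^2(C^2-1))=\det(g\bar g)$ is a norm. This settles corank zero.

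\emph{Arbitrary corank.} For $z\in\fZ_W$ we have $(zf)_a=z(f_a)$, and~\eqref{eq:cell} reduces us to $k\le1$. Let $z\in\fZ_V$. Write $f'^\flat=\cR\phi'$, transfer $\phi'$, and let $(f_1^W)$ be the transfer of $f'$ given by Proposition~\ref{prop:R}. Since $z$ commutes with $\cR$, the corank zero case gives $zf'\leftrightarrow(zf_1^W)$. The difference $f^W-f_1^W$ has vanishing orbital integrals. By Proposition~\ref{prop:trace}, so does $z(f^W-f_1^W)$.
\end{proof}

\subsection{Character identities}

\begin{theorem}\label{thm:identity}
There is a constant $\kappa\ne0$ such that
\begin{equation}\label{eq:main}
J_\pi(f^W)=\kappa\,\varepsilon(W)^{m+r}I_{\BC(\pi)}(f')
\end{equation}
whenever $f'\leftrightarrow(f^W)$ and $\pi$ is a distinguished irreducible tempered representation of $\U(V)\times\U(W)$.
\end{theorem}

\begin{proof}
For a collection $\mathbf f=(f^W)$ put
\[
J_\Pi(\mathbf f)=\sum_W\varepsilon(W)^{m+r}\sum_{\BC(\pi)=\Pi}J_\pi(f^W).
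\]
At most one term is nonzero, by Subsection~\ref{subsec:reps}. By Theorem~\ref{thm:transfer} and Proposition~\ref{prop:trace}, the rule $I_\bullet(f')\mapsto J_\bullet(\mathbf f)$ for $f'\leftrightarrow\mathbf f$ is well defined, and is a multiple of an isometry from a subspace $\cD\subset L^2(\cT,b\rd\Pi)$ to $L^2(\cT,\mathrm d\Pi)$. By Lemma~\ref{lem:separation}, $\cD$ is dense. Let $\mathsf S$ be the extension of this map to $L^2(\cT,b\rd\Pi)$.

Let $z\in\fZ$ be real on $\cT$. Proposition~\ref{prop:center} gives $\mathsf Sz=z\mathsf S$ on $\cD$. The spaces $(z\pm i)\cD$ are dense: if $x$ is orthogonal to one of them, apply Lemma~\ref{lem:separation} to $D=\bar x(z\pm i)b$. Hence $\mathsf S$ commutes with $(z\pm i)^{-1}$, and therefore with all bounded Borel functions of $z$. The functions $z$ generate the Borel algebra of $\cT$. So $\mathsf S$ is multiplication by a measurable function $\kappa(\Pi)$, with $|\kappa(\Pi)|^2\doteq b(\Pi)$.

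Given $f'$, write $f'^\flat=\cR\phi'$, transfer $\phi'$, and let $\mathbf f$ be the resulting transfer of $f'$. We have $(n-1)+(k-r-1)\equiv m+r\pmod2$. So Propositions~\ref{prop:R} and~\ref{prop:unipotent} give a constant $\kappa\ne0$, independent of $f'$, such that
\[
\int_\cT\kappa(\Pi)I_\Pi(f')\rd\Pi=\int_\cT J_\Pi(\mathbf f)\rd\Pi=\kappa\int_\cT I_\Pi(f')\rd\Pi .
\]
Lemma~\ref{lem:separation} applies to $D=\kappa(\cdot)-\kappa$, with $z=z_0$. Thus $\kappa(\Pi)=\kappa$ almost everywhere. For every matching pair we now have $J_\Pi(\mathbf f)=\kappa I_\Pi(f')$ almost everywhere, and hence everywhere by continuity. If $\pi$ is distinguished, it is the only representation that can contribute to $J_{\BC(\pi)}(\mathbf f)$. This gives~\eqref{eq:main}.
\end{proof}

\subsection{Character identity and matching}
The converse holds for each hermitian space separately.

\begin{theorem}\label{thm:converse}
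Fix $W$ and test functions $f^W$ and $f'$. The following are equivalent.
\begin{enumerate}
\item The identity~\eqref{eq:main} holds for all distinguished irreducible tempered representations $\pi$ of $\U(V)\times\U(W)$.
\item We have $\Omega(\gamma')O(\gamma',f')=O(\gamma,f^W)$ whenever $\gamma\in\cA^W$ matches $\gamma'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:transfer}, $f'$ has a transfer; let $f_1^W$ be its component at $W$. By Theorem~\ref{thm:identity}, condition~(1) says that $J_\pi(f^W-f_1^W)=0$ for all tempered $\pi$. Condition~(2) says that all orbital integrals of $f^W-f_1^W$ vanish. These are equivalent by Proposition~\ref{prop:trace}, since both integrands there are continuous.
\end{proof}

\end{document}
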